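\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ex}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\sm}{\mathsf m}

\title{The Optimal Rate of Eigenstate Thermalization\\ for Generalized Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u_1,\dots,u_N$ be the eigenvectors of a generalized Wigner matrix and let $A$ be deterministic and traceless. The known bounds on $\max_{i,j}|\Ex{u_i,Au_j}|$ lose a factor $N^\epsilon$. We remove this loss: with probability $1-N^{-D}$, the maximum is at most $C_D(\|A\|_2\sqrt{\log N}+\|A\|\log N)/N$. This order is attained for every self-adjoint $A$ in the symmetry class of the matrix. We also identify the asymptotic law of the maximum. It gives the sharp constant, which depends on the variance profile, and a Gumbel limit when $\|A\|\le N^{-\epsilon}\|A\|_2$. The main tool is a sign symmetry of Gaussian-divisible matrices, which turns all overlaps into quadratic forms in independent signs.
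\end{abstract}

\section{Introduction}
\subsection{Background and History}

The eigenstate thermalization hypothesis \cite{Deutsch,Srednicki} predicts that an observable, written in the eigenbasis of a chaotic Hamiltonian, is diagonal up to small fluctuations. For the eigenvectors of an $N\times N$ Wigner matrix, Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES} proved that, with overwhelming probability,
\begin{equation}\label{old}
\max_{i,j}|\Ex{u_i,Au_j}-\delta_{ij}\Ex A|\le N^{\epsilon}\,\frac{\|A\|}{\sqrt N}.
\end{equation}
Adhikari, Dubova, Xu and Yin \cite{ADXY} extended \eqref{old} to generalized Wigner matrices whose variance matrix has a square root with all entries comparable to $1/N$. They also bounded $\Ex{u_i,A\bar u_j}$.

Other work improved the right side to $N^{\epsilon}\|A-\Ex A\|_2/N$, where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. For Wigner matrices this was done in the bulk in \cite{CESrank} and in the whole spectrum in \cite{CEH}. Bounds of this form were then obtained for Wigner-type matrices in the bulk \cite{ER}. Recently Erd\H{o}s, Henheik and Riabov \cite{EHR} treated correlated mean-field matrices in all spectral regimes, and theirs is the best available result for generalized Wigner matrices. All of these bounds contain the factor $N^\epsilon$. Finitely many overlaps of a Wigner matrix are known to be Gaussian \cite{CESnormal,BC}, but this does not control a maximum of $N^2$ of them.

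To our knowledge, the loss has been removed only for eigenvector entries, which correspond to observables of rank one. Benigni and Lopatto \cite{BL} proved delocalization at the rate $\sqrt{\log N/N}$. Gumbel laws for the largest entries were found by Bao, Bucht and Schnelli \cite{BBS} and by Osman \cite{Osman}.

Here we find the true size and the asymptotic law of the left side of \eqref{old}. We allow observables of any rank, we cover the whole spectrum, and we make no assumption on the square root of the variance matrix. The results appear to be new already for Wigner matrices. We do not treat the more general ensembles of \cite{ER,EHR}.

\subsection{Difficulties at the logarithmic scale}

The proofs of \eqref{old} bound one overlap by a sum of $N^\epsilon$ neighbouring ones, so the loss is built into the method. We need a source of sub-Gaussian tails for individual overlaps.

We find one in matrices $H=X+\fB$, where $\fB$ is a small GOE or GUE matrix. Changing the signs of the eigenvectors of $X$ fixes $X$ and preserves the law of $\fB$. Hence $\Ex{u_i,Au_j}$ has the law of a quadratic form in independent signs, and the Hanson--Wright inequality applies. Its coefficients are random, but they can be controlled by a weak form of thermalization in which any polynomial gain is enough. We obtain this gain by the method of characteristics, as in \cite{SW,CEH}.

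The second difficulty is to remove $\fB$. Overlaps are not smooth functions of the matrix, and among $N$ eigenvalues there are always nearly degenerate pairs. We trap the maximum between two smooth quantities, and we show by a random rotation that the degenerate clusters do not contribute. The comparison itself combines known ideas: moment matching \cite{TV}, regularization below the eigenvalue spacing \cite{KY,BL}, a smooth maximum \cite{LLM}, and the iteration of \cite{EX} for small probabilities, which is also used in \cite{Osman}.

\subsection{Conventions and Notation}

We write $\|A\|$, $\|A\|_2$ and $\|A\|_1$ for the operator, Hilbert--Schmidt and trace norms, none of them normalized. We set $\Ex A=N^{-1}\tr A$ and $\mathring A=A-\Ex A$. An event has \emph{overwhelming probability} if its complement has probability at most $N^{-D}$ for every $D$ and all large $N$. We write $Y\prec Z$ if, for every $\epsilon>0$, $|Y|\le N^\epsilon Z$ with overwhelming probability, uniformly in all parameters. Throughout, $N$ is large.

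Let $\varrho$ be the semicircle law on $[-2,2]$ and $m$ its Stieltjes transform. Define $\gamma_i$ by $\varrho([-2,\gamma_i])=(i-\frac12)/N$, and let $\Delta_i=N^{-2/3}\min(i,N+1-i)^{-1/3}$. We use the elementary estimates
\begin{equation}\label{spacing}
|\gamma_k-\gamma_i|\ge c\max\Big\{(\Delta_i+\Delta_k)|k-i|^{2/3},\ \frac{|k-i|}N\Big\},\qquad
\Im m(E+\ii\eta)\asymp\sqrt{2-|E|+\eta},
\end{equation}
the second for $|E|\le2$ and $0<\eta\le1$.

\section{Main Results}

\begin{assumption}\label{ass}
$W$ is real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), with independent centered entries $(w_{ab})_{a\le b}$. The variances $S_{ab}=\E|w_{ab}|^2$ satisfy $\sum_bS_{ab}=1$ and $S_{ab}\ge c/N$, and $\E|\sqrt Nw_{ab}|^p\le C_p$ for all $p$. Put $T_{ab}=\E w_{ab}^2$ for $a\ne b$ and $T_{aa}=0$. If $\beta=2$, we require $|T_{ab}|\le(1-c)S_{ab}$.
\end{assumption}

This includes the setting of \cite{ADXY}, where $T=0$ in the complex case. Constants may depend on $c$ and $(C_p)$. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues and $u_1,\dots,u_N$ any orthonormal eigenbasis, real if $\beta=1$. Let $G(z)=(W-z)^{-1}$. We take the following results from random matrix theory as input.

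\begin{theorem}\label{local}
Let $x,y$ be deterministic unit vectors and $B$ a deterministic matrix.
\begin{enumerate}
\item[(i)] \cite{EYY,EKYY,BEKYY} We have $|\lambda_i-\gamma_i|\prec\Delta_i$ and $|\Ex{x,u_i}|\prec N^{-1/2}$. For $|z|\le10$ and $\eta=\Im z\ge N^{-1+\epsilon}$, we have $|\Ex G-m|\prec(N\eta)^{-1}$ and $|\Ex{x,(G-m)y}|\prec(N\eta)^{-1/2}$.
\item[(ii)] \cite[Theorem 2.1]{EKS} For every $\epsilon>0$ there is $\epsilon'>0$ such that, with overwhelming probability, $|\tr(G-m)B|\le N^\epsilon\|B\|$ and $|\Ex{x,(G-m)y}|\le N^{-1/2+\epsilon}$ for all non-real $z$ with $|z|\le10$ and $\operatorname{dist}(z,[-2,2])\ge N^{-\epsilon'}$.
\end{enumerate}
\end{theorem}

Our first result is the upper bound.

\begin{theorem}\label{main}
For every $D>0$ there is $C_D$ such that, for every deterministic $A\in\mathbb C^{N\times N}$, with probability at least $1-N^{-D}$,
\[
\max_{i,j}|\Ex{u_i,Au_j}-\delta_{ij}\Ex A|\le\frac{C_D}{N}\Big(\|\mathring A\|_2\sqrt{\log N}+\|\mathring A\|\log N\Big).
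\]
If $\beta=2$, then $\max_{i,j}|\Ex{u_i,A\bar u_j}|$ obeys the same bound with $A$ in place of $\mathring A$.
\end{theorem}

For traceless $A$ with $\|A\|\le1$, this replaces $N^\epsilon/\sqrt N$ in the main theorem of \cite{ADXY} by $C\sqrt{\log N/N}$. For $A$ of rank one, it recovers the delocalization rate of \cite{BL}.

From now on $\|A\|_2=1$. In the \emph{direct case} $\tr A=0$, and we put $\cA_{ij}=N\Ex{u_i,Au_j}$. In the \emph{conjugate case} $\beta=2$, and we put $\cA_{ij}=N\Ex{u_i,A\bar u_j}$. In both cases
\[
\Lambda=\max_{i,j}|\cA_{ij}|.
\]

To describe the law of $\Lambda$ we need the variance of an overlap. For a traceless matrix $B$ with diagonal $\mathbf b\in\mathbb C^N$, and for $x,y\in[-2,2]$, define
\begin{equation}\label{sigma}
\sigma_B^2(x,y)=\|B\|_2^2+\sum_{k\ge1}U_k(x/2)U_k(y/2)\,\Ex{\mathbf b,S^k\mathbf b},
\end{equation}
where $U_k$ are the Chebyshev polynomials of the second kind. The vector $\mathbf b$ is orthogonal to the constants, and on that subspace $S$ has norm at most $1-c$. So the series and its derivatives converge uniformly. Moreover $\sigma_B\asymp\|B\|_2$, because
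\[
\sum_{k\ge0}s^kU_k(\cos\vartheta)U_k(\cos\vartheta')=\frac{1-s^2}{|1-se^{\ii(\vartheta+\vartheta')}|^2\,|1-se^{\ii(\vartheta-\vartheta')}|^2}.
\]

Let $A=\sum_p\theta_pq_pq_p^*$ be Hermitian and traceless, and real if $\beta=1$. Fix $\kappa>0$, and let $\theta_1,\dots,\theta_R$ be the eigenvalues of modulus greater than $N^{-\kappa}$. Let $A'=\sum_{p\le R}\theta_pq_pq_p^*$, and let $A''$ be the traceless part of $A-A'$. Define
\begin{equation}\label{Z}
Z_{ij}=\sum_{p\le R}\theta_p(\bar g_{ip}g_{jp}-\delta_{ij})+\sigma_{A''}(\gamma_i,\gamma_j)\,\xi_{ij}.
\end{equation}
Here the $g_{ip}$ are independent standard real or complex Gaussians, according to $\beta$. The matrix $\xi$ is an independent GOE or GUE matrix with $\E|\xi_{12}|^2=1$.

\begin{theorem}\label{law}
For every sufficiently small $\kappa>0$ there is $c>0$ such that, for all such $A$ and all $x$,
\[
\Pb\Big(\max_{i,j}|Z_{ij}|\le x-N^{-c}\Big)-N^{-c}\le\Pb(\Lambda\le x)\le\Pb\Big(\max_{i,j}|Z_{ij}|\le x+N^{-c}\Big)+N^{-c}.
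\]
\end{theorem}

\begin{corollary}\label{cor}
Let $A$ be as in Theorem \ref{law}, and let $\sigma_*=\max_{[-2,2]^2}\sigma_A$.
\begin{enumerate}
\item[(i)] With probability tending to one, $\Lambda\asymp\sqrt{\log N}+\|A\|\log N$.
\item[(ii)] If $\|A\|\sqrt{\log N}\to0$, then $\Lambda/\big(\sigma_*\sqrt{4\beta^{-1}\log N}\big)\to1$ in probability.
\item[(iii)] Suppose $\|A\|\le N^{-\epsilon}$, and define $x_N$ by $\sum_{i<j}\Pb\big(\sigma_A(\gamma_i,\gamma_j)|\xi_{ij}|>x_N\big)=1$. Then for every $y\in\mathbb R$,
\[
\Pb\big(\beta x_N(\Lambda-x_N)/\sigma_*^2\le y\big)\to\exp(-e^{-y}).
\]
\end{enumerate}
\end{corollary}

For example, if $S_{ab}=1/N$ and $\beta=2$, then $\sigma_A=1$, and (iii) says that $\Lambda^2-\log(N^2/2)$ is asymptotically Gumbel.

We now introduce the objects used in the proofs. We fix exponents $0<\delta\ll\tau\ll\kappa\ll1$, each small in terms of the next, and put $t=N^{-\tau}$. We write $Y=O_t(Z)$ if $Y\prec t^{-C}Z$ for an absolute constant $C$.

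First we construct a Gaussian-divisible matrix close to $W$. Let $\fB_s$ be a matrix Brownian motion such that $\fB_1$ is GOE or GUE with off-diagonal variance $1/N$. Let $\Sigma_{ab}$ and $\Sigma^0_{ab}$ be the covariances of $w_{ab}$ and $(\fB_1)_{ab}$, viewed as real random vectors. Then $\Sigma_{ab}\ge c\Sigma^0_{ab}$. Put $\ell=1+Lt$ with a large constant $L$. Independently for $a\le b$, let $x_{ab}$ be a copy of $\ell w_{ab}$ with probability $\ell^{-3}$, and otherwise a centered Gaussian with covariance
\[
(1-\ell^{-3})^{-1}\big[(1-\ell^{-1})\Sigma_{ab}-t\Sigma_{ab}^0\big].
\]
Let $X=(x_{ab})$ be independent of $\fB$, and set
\[
H_s=X+\fB_s,\qquad H=H_t,\qquad v_s=1-(t-s)\big(1+(2-\beta)/N\big).
\]
The entries of $H$ and $W$ have the same moments up to order three, and their fourth moments differ by $O(tN^{-2})$. For $0\le s\le t$, the matrix $H_s/\sqrt{v_s}$ satisfies Assumption \ref{ass} with uniform constants.

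\begin{definition}
Let $\cZ_i=\{\gamma_i+\Delta_i(n/N+\ii N^{-\delta}):n\in\mathbb Z,\ |n|\le N^{1+\delta/20}\}$ and $\cZ=\bigcup_i\cZ_i$. For $z\in\cZ$ let $f_z(\lambda)=(\Im z)^2/|\lambda-z|^2$, and also write $f_z$ for this function of the matrix. Put $\phi_z^+=f_z$, $\phi^-_z=f_z/\tr f_z$ and
\[
\Xi^\pm=\max_{z,z'\in\cZ}N\|\phi_z^\pm A\phi_{z'}^\pm\|.
\]
In the conjugate case, $\phi_{z'}^\pm$ is transposed. A matrix is \emph{rigid} if $|\lambda_i-\gamma_i|\le N^{\delta/20}\Delta_i$ for all $i$. Link $i$ and $i+1$ if $\lambda_{i+1}-\lambda_i\le N^{-\delta/2}\Delta_i$. The connected components are called \emph{clusters}, and an index is \emph{isolated} if it forms a cluster by itself.
\end{definition}

\begin{lemma}\label{det}
For a rigid matrix and $z\in\cZ$, the following hold.
\begin{enumerate}
\item[(a)] $N^{-3\delta}\le\tr f_z\le N^\delta$ and $N^{-1}\sum_k|\lambda_k-z|^{-1}\le N^{2\delta}$.
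\item[(b)] $\Xi^-\le\Lambda\le(1+N^{-1})\Xi^+$ and $\Xi^+\le(\max_z\tr f_z)^2\,\Xi^-$.
\item[(c)] There is a cluster $I(z)$ with $\sum_{k\notin I(z)}f_z(\lambda_k)\le N^{-\delta/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in\cZ_i$. If $|k-i|>N^{\delta/10}$, then $|\lambda_k-z|\ge\frac12|\gamma_k-\gamma_i|$ by \eqref{spacing}. These $k$ contribute $O(N^{-2\delta})$ and $O(\log N)$ to the two sums in (a). For the other $k$ use $|\lambda_k-z|\ge\Im z\ge N^{-1-\delta}$. Together with $f_z(\lambda_i)\ge N^{-3\delta}$, this gives (a).

Among these other $k$, those with $|\lambda_k-\Re z|\le N^{-2\delta/3}\Delta_i$ lie in one cluster, since $\Delta_k\ge\frac12N^{-\delta/30}\Delta_i$. The rest have $f_z(\lambda_k)\le N^{-2\delta/3}$. This gives (c).

For (b), expand in the eigenbasis. The first inequality is the triangle inequality. The second holds because the point $z\in\cZ_i$ nearest to $\lambda_i$ has $f_z(\lambda_i)\ge1-N^{-2+2\delta}$. The third follows from the definition.
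\end{proof}

The last two lemmas of this section are proved in Section \ref{sec:last}.

\begin{lemma}[Comparison]\label{comp}
For every $D>0$, uniformly in $x>0$,
\[
\Pb\big(\Xi^\pm(W)\ge(1+N^{-\delta/3})x\big)\le(1+N^{-\tau/3})\,\Pb\big(\Xi^\pm(H)\ge x\big)+N^{-D}.
\]
The same holds with $W$ and $H$ exchanged.
\end{lemma}

\begin{lemma}[Overcrowding]\label{crowd}
For fixed $K\ge2$ and $\delta',\epsilon>0$, the eigenvalues of $H$ satisfy
\[
\Pb\big(\lambda_{i+K-1}-\lambda_i\le N^{-\delta'}\Delta_i\big)\le N^{\epsilon-\delta'(K-1)(1+\beta K/2)}.
\]
\end{lemma}

Estimates of this kind are known \cite{ESY,BL}, and we include a short proof of the version we need. It implies that for the matrix $H$, and for a suitable $K=K(\delta,D)$,
\begin{equation}\label{clusters}
\Pb(i\text{ is not isolated})\le N^{-3\delta/4},\qquad \Pb(\text{some cluster has more than $K$ elements})\le N^{-D}.
\end{equation}

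\section{Bounds for the Gaussian-divisible matrix}

\subsection{Bounds on $\tr GAGA^*$ at the global scale}

A leading term of the following type is discussed in the introduction of \cite{ADXY}. We need an error that is uniform in the Hilbert--Schmidt norm.

\begin{lemma}\label{global}
Let $X$ be any matrix satisfying Assumption \ref{ass}. Let $G_k=(X-\zeta_k)^{-1}$, where $|\zeta_k|\le10$, $|\Im\zeta_k|\ge\eta$ and $\eta\le\frac12$. In the direct case,
\[
\tr G_1AG_2A^*-\iint\frac{\sigma_A^2(x,y)\,\varrho(dx)\varrho(dy)}{(x-\zeta_1)(y-\zeta_2)}\prec N^{-1/2}\eta^{-C}.
\]
In the conjugate case the same holds with $G_2^t$ in place of $G_2$, and with $T$ in place of $S$ in \eqref{sigma}.
\end{lemma}

\begin{proof}
We may assume $\eta\ge N^{-1/10}$. Put $Y=G_1AG_2$, $F=\tr YA^*$ and $m_k=m(\zeta_k)$. For a matrix $P$, let $[P]_{ab}=\max_{p,q\in\{a,b\}}|P_{pq}|$. Then
\begin{equation}\label{brackets}
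\sum_{a,b}[P]_{ab}^2\le CN\|P\|_2^2,\qquad\sum_{a,b}[P]_{ab}\le CN\|P\|_1.
\end{equation}
Suppose we add to $X$ a Hermitian matrix $\Theta$ supported on the entries $(a,b)$ and $(b,a)$. By the resolvent identity,
\begin{equation}\label{pert}
G_k\mapsto G_k-G_k\Theta_kG_k,\qquad Y\mapsto(1-G_1\Theta_1)Y(1-\Theta_2G_2),
\end{equation}
where $\Theta_k$ is supported on $\{a,b\}^2$ and $\|\Theta_k-\Theta\|\le\|\Theta\|^2/\eta$.

\emph{Fluctuation.} Let $F^{ab}$ be the value of $F$ after resampling $x_{ab}$. By \eqref{pert},
\[
|F-F^{ab}|\prec\sum_P\Big(N^{-1/2}(|P_{ab}|+|P_{ba}|)+N^{-1}\eta^{-C}[P]_{ab}\Big),
\]
where $P$ runs over $YA^*G_1$, $G_2A^*Y$ and $Y$. Each of these has $\|P\|_2\le\eta^{-3}$, so $\sum_{a\le b}|F-F^{ab}|^2\prec N^{-1}\eta^{-C}$. For $p\ge2$, the moment Efron--Stein inequality \cite[Theorem 2]{BBLM} gives
\[
\|F-\E F\|_{L^p}\le C_p\Big\|\Big(\sum_{a\le b}|F-F^{ab}|^2\Big)^{1/2}\Big\|_{L^p}.
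\]
Hence $F-\E F\prec N^{-1/2}\eta^{-C}$.

\emph{Expectation.} Let $B$ be deterministic with $\|B\|_2=1$. In $\E\tr XYB=\sum_{a,b}\E x_{ab}(YB)_{ba}$ we use the Taylor expansion
\[
\E x_{ab}h=S_{ab}\E\partial_{ba}h+T_{ab}\E\partial_{ab}h+O\Big(\E\big[(|x_{ab}|^3+|x_{ab}|/N)\sup|\partial^2h|\big]\Big).
\]
The supremum is over values of the entry between $0$ and $x_{ab}$. For $h=(YB)_{ba}$, \eqref{pert} shows that it is $\prec\eta^{-C}([YB]_{ab}+[Y]_{ab}[G_2B]_{ab})$. By \eqref{brackets}, the remainders add up to $\prec N^{-1/2}\eta^{-C}$. The first derivatives are
\[
-\partial_{ba}h=(G_1)_{bb}(YB)_{aa}+Y_{bb}(G_2B)_{aa},\qquad
-\partial_{ab}h=(G_1)_{ba}(YB)_{ba}+Y_{ba}(G_2B)_{ba}.
\]
By Cauchy--Schwarz, the second pair contributes at most $CN^{-1}(\|G_1\|_2\|YB\|_2+\|Y\|_2\|G_2B\|_2)\le CN^{-1/2}\eta^{-C}$.

In the first pair, the isotropic law lets us replace $(G_1)_{bb}$ by $m_1$ and $(G_2B)_{aa}$ by $m_2B_{aa}$. It also lets us replace $\tr AG_2B$ by $m_2\tr AB$. The three errors are $\prec(N\eta)^{-1/2}$ times $\|YB\|_1$, $\|Y\|_2\|B\|_2$ and $\|BA\|_1$, respectively.

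Let $\mathcal S[P]$ be the diagonal matrix with entries $\sum_bS_{ab}P_{bb}$. Since $(X-\zeta_1)Y=AG_2$ and $-\zeta_1-m_1=1/m_1$, and since $B$ was arbitrary, we obtain
\[
\big\|\E Y-m_1m_2\mathcal S[\E Y]-m_1m_2A\big\|_2\prec N^{-1/2}\eta^{-C}.
\]
The map $\mathcal S$ is a contraction for $\|\cdot\|_2$, and $1-|m_1m_2|\ge c\eta$. So, up to the allowed error, $\E F=\sum_{k\ge0}(m_1m_2)^{k+1}\tr\mathcal S^k[A]A^*$. This is the stated integral, because $\int U_k(x/2)(x-\zeta)^{-1}\varrho(dx)=(-1)^km(\zeta)^{k+1}$.

In the conjugate case, the terms $Y_{bb}(G_2B)_{aa}$ and $Y_{ba}(G_2B)_{ba}$ change places. So $T$ replaces $S$ in $\mathcal S$. The matrix $T$ is Hermitian with $\|T\|\le1-c$, and the rest is unchanged.
\end{proof}

\subsection{Bounds on the energy profile}

Let $\varrho_s$ be the semicircle law of variance $v_s$, with Stieltjes transform $m_s$. Then $\zeta=-1/m_s(\zeta)-v_sm_s(\zeta)$. Define
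\[
\omega_s(\zeta)=\zeta+(v_s-v_0)m_s(\zeta),\qquad\text{so that}\quad m_0(\omega_s(\zeta))=m_s(\zeta).
\]
For non-real $z$, we have $\omega_t(z)=-\sqrt{v_0}(\mu+1/\mu)$ with $\mu=\sqrt{v_0}\,m(z)$ and $|\mu|\le1-t/2$. Since $|\mu+1/\mu+2\cos\vartheta|\ge(1-|\mu|)^2$,
\begin{equation}\label{dist}
\operatorname{dist}(\omega_t(z),\operatorname{supp}\varrho_0)\ge t^2/5.
\end{equation}
By rigidity, the distance to the spectrum of $X$ is at least $t^2/6$ with overwhelming probability. Put
\[
z_i=\gamma_i+\ii N^{-4/7},\qquad\omega_i=\omega_t(z_i),\qquad\Pi_i=\frac{|X-\omega_i|^{-2}}{\tr|X-\omega_i|^{-2}}.
\]

\begin{lemma}\label{profile}
There is an absolute constant $c_0\in(0,1/14]$ with the following property. For deterministic unit vectors $q,q'$ and deterministic traceless $B$ with $\|B\|_2\le1$,
\[
\|N\Pi_i\|=O_t(1),\qquad\Ex{q,N\Pi_iq'}=\Ex{q,q'}+O_t(N^{-c_0}),\qquad N\tr\Pi_iB=O_t(N^{-c_0}).
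\]
With overwhelming probability, $N^2\tr\Pi_iB\Pi_jB^*=\sigma_B^2(\gamma_i,\gamma_j)+O(\sqrt t)$, and in the conjugate case $N^2\tr\Pi_iA\Pi_j^tA^*\le C$.
\end{lemma}

\begin{proof}
The function $p_i(x)=(x-\omega_i)^{-1}(x-\bar\omega_i)^{-1}$ is analytic and $O(t^{-4})$ within distance $t^2/10$ of $\operatorname{supp}\varrho_0$. Write $p_i(X)$ as a Cauchy integral of the resolvent over the contour at distance $t^2/20$. Since $\Ex{p_i(X)}\ge c$, the first two claims follow from \eqref{dist} and Theorem \ref{local}(ii), applied to $X/\sqrt{v_0}$ with $\epsilon=1/8$.

For the third claim, split $B=B_1+B_2$ according to whether the singular values exceed $N^{-1/4}$. Then $\|B_1\|_1\le N^{1/4}$ and $\|B_2\|\le N^{-1/4}$. The isotropic bound for $B_1$ and the averaged bound for $B_2$ give $|\tr(G-m)B|\le2N^{-1/8}$ on the contour.

For the last claims, apply Lemma \ref{global} to $X/\sqrt{v_0}$ where both contour variables satisfy $|\Im\zeta|\ge N^{-c}$, with $c$ a small absolute constant. On the rest of the contours the integrands are $O(t^{-C})$. This gives, up to $O_t(N^{-c_0})$,
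\[
N^2\tr\Pi_iB\Pi_jB^*=\iint\tilde\sigma_B^2\big(x/\sqrt{v_0},\,y/\sqrt{v_0}\big)\,\nu_i(dx)\nu_j(dy).
\]
Here $\nu_i$ is the probability measure proportional to $p_i\varrho_0$, and $\tilde\sigma_B$ is defined with the variance matrix of $X/\sqrt{v_0}$. That matrix differs from $S$ by $O(t)$ in norm, so $\tilde\sigma_B^2=\sigma_B^2+O(t)$. Moreover
\[
\int|x-\omega_i|^2\,\nu_i(dx)=\frac{\Im\omega_i}{\Im m(z_i)}\le Ct,\qquad|\omega_i-\gamma_i|\le Ct.
\]
As $\sigma_B^2$ is Lipschitz, the direct claim follows. In the conjugate case we only use that the kernel is bounded.
\end{proof}

\subsection{Bounds along the flow}

Let $(\psi_\alpha)$ be an orthonormal eigenbasis of $X$, chosen as a function of $X$ and real if $\beta=1$. The indices $\alpha,\mu$ will refer to this basis: $q(\alpha)=\Ex{\psi_\alpha,q}$ and $B_{\alpha\mu}=\Ex{\psi_\alpha,B\psi_\mu}$. In this subsection and in the computations of Sections \ref{sec:upper} and \ref{sec:law}, the $u_i$ are the eigenvectors of $H$.

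\begin{lemma}\label{flow}
Uniformly over $X$-measurable matrices $B$ and vectors $b$,
\begin{align}
u_i(\alpha)&=O_t(N^{-1/2}),\label{deloc}\\
\Ex{u_i,Bu_j}&=\delta_{ij}\tr\Pi_iB+O_t(N^{-1/14}\|B\|),\label{que}\\
\sum_\alpha b_\alpha u_i(\alpha)u_j(\alpha)&=O_t(N^{-1/2}\|b\|_\infty)\qquad\text{if }\beta=2.\label{que2}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $B$ is Hermitian with $\|B\|\le1$. We use that a continuous martingale $M$ with $[M]\le N^C$ satisfies $\sup|M|\prec[M]^{1/2}+N^{-10}$. This follows from the exponential martingale inequality and a dyadic decomposition. All estimates below hold simultaneously in time and in the spectral parameter, by a union bound over a polynomial net and continuity.

\emph{One resolvent.} Fix $s_0\le t$ and $\zeta$ with $|\zeta|\le4$ and $\Im\zeta>0$. Put $\sm=m_{s_0}(\zeta)$ and $\rho=\Im\sm$, and assume $N\rho\Im\zeta\ge N^\epsilon$. For $s\le s_0$, let $\zeta_s=\zeta+(v_{s_0}-v_s)\sm$, $\eta_s=\Im\zeta_s$ and $G=(H_s-\zeta_s)^{-1}$. Then $m_s(\zeta_s)=\sm$, and It\^o's formula gives
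\begin{equation}\label{ito}
dG=-G\,d\fB\,G+\Big(r_sG^2+\frac{2-\beta}NG^3\Big)ds,\qquad r_s=\Ex G-\dot v_s\sm.
\end{equation}
The local law for $H_s$ gives $r_s\prec(N\eta_s)^{-1}$ and $\Ex{GG^*}\prec\rho/\eta_s$. Also $\int_0^{s_0}\rho\,\eta_s^{-a}ds\le C(\Im\zeta)^{1-a}$ for $a\ge2$. The process $\Ex{GB}$ has drift $\prec\rho/(N\eta_s^2)$, and its quadratic variation grows at rate $\prec\rho/(N^2\eta_s^3)$. Hence
\begin{equation}\label{one}
\Ex{(H_{s_0}-\zeta)^{-1}B}-\Ex{(X-\omega_{s_0}(\zeta))^{-1}B}\prec\frac1{N\Im\zeta}.
\end{equation}

Next, $\Im G_{\alpha\alpha}=\eta_s\|G\psi_\alpha\|^2$. So by \eqref{ito}, the drift and the rate of quadratic variation of $\log\Im G_{\alpha\alpha}$ are both $\prec(N\eta_s^2)^{-1}$, whose integral is $O(N^{-\epsilon})$. Thus $\Im G_{\alpha\alpha}$ changes by at most a factor $2$, with overwhelming probability. Take $s_0=t$ and $\zeta=\gamma_i+\ii\eta$ with $\eta=N^{2\epsilon}\Delta_i$. By rigidity, \eqref{dist} and \eqref{spacing},
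\[
|u_i(\alpha)|^2\le2\eta\,\Im\big((H-\zeta)^{-1}\big)_{\alpha\alpha}\le C\eta\rho\,t^{-4}\le CN^{-1+3\epsilon}t^{-4}.
\]
This proves \eqref{deloc}.

If $\beta=2$, the law of $(X,H)$ is invariant under conjugating $H$ by $\sum_\alpha e^{\ii\vartheta_\alpha}\psi_\alpha\psi_\alpha^*$ with independent uniform phases. This multiplies the terms in \eqref{que2} by $e^{2\ii\vartheta_\alpha}$. So \eqref{que2} follows from \eqref{deloc} and Hoeffding's inequality.

\emph{Two resolvents.} Fix $i,j$. After subtracting a scalar from $B$, we may assume $\tr\Pi_iB=0$ and $\|B\|\le2$. Let $\eta=N^{-4/7}$. Consider the two trajectories $\zeta_{1,s},\zeta_{2,s}$ that end at $z_i,z_j$ at time $t$, with corresponding quantities $G_k,\sm_k,\rho_k,\eta_k$. Since $\rho_k\ge c\sqrt\eta$, the minimum $\eta_*=\min(\eta_1,\eta_2)$ satisfies
\begin{equation}\label{int}
\int_0^t\eta_*^{-a}\,ds\le C\eta^{1/2-a}\qquad(a\ge2).
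\end{equation}
Put $\Phi_s=\Ex{\Im G_1\,B\,\Im G_2\,B}$. It is a linear combination of four traces $\Ex{G_1BG_2B}$, in which each $G_k$ may be replaced by its adjoint. The following estimates hold for all four choices, with $\zeta_{k,s}$ and $\sm_k$ conjugated accordingly. In each case $\Ex{|G_1BG_2|^2}=\Phi_s/(\eta_1\eta_2)$.

We first claim that
\begin{equation}\label{GGB}
\Ex{G_1G_2B}\prec t^{-6}+(N\eta_*^2)^{-1}.
\end{equation}
The left side is the divided difference of $\zeta\mapsto\Ex{(H_s-\zeta)^{-1}B}$ at $\zeta_{1,s},\zeta_{2,s}$. By Harnack's inequality for $\Im m_s$, the bound \eqref{one} applies on the discs of radius $\eta_*/2$ around these points. So the error in \eqref{one} has divided difference $\prec(N\eta_*^2)^{-1}$; when the points are within $\eta_*/4$ of each other we use Cauchy's estimate. With $w_k=-1/\sm_k-v_0\sm_k$, the main term has divided difference
\[
\Ex{(X-w_1)^{-1}(X-w_2)^{-1}B}\,\frac{1-v_0\sm_1\sm_2}{1-v_s\sm_1\sm_2}.
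\]
The trace would vanish if $w_2$ were replaced by $\bar w_1$, because $\tr\Pi_iB=0$. By \eqref{dist} it is therefore $O(t^{-6}|\sm_2-\bar\sm_1|)$. Since $|\sm_k|<1$, we have $|\sm_2-\bar\sm_1|\le|1-\sm_1\sm_2|\le2|1-v_s\sm_1\sm_2|$. This proves \eqref{GGB}.

By \eqref{ito}, the martingale part of $d\Ex{G_1BG_2B}$ is $-\Ex{d\fB\,(G_1BG_2BG_1+G_2BG_1BG_2)}$. Its quadratic variation grows at rate at most $C\Phi_s/(N^2\eta_*^4)$. The drift is
\[
\Ex{G_1G_2B}^2+\frac{2-\beta}N\Ex{(G_1BG_2)^tG_2BG_1}+\Big[r_{1,s}\Ex{G_1^2BG_2B}+\frac{2-\beta}N\Ex{G_1^3BG_2B}+(1\leftrightarrow2)\Big].
\]
The second term is at most $\Phi_s/(N\eta_*^2)$. By Cauchy--Schwarz, the terms in brackets are
\[
\prec\sum_k\frac1{N\eta_k}\Big(\frac{\Phi_s}{\eta_1\eta_2}\Big)^{1/2}\Big(\frac{\rho_k}{\eta_k}\Big)^{1/2}\le\sum_k\frac{\sqrt{\Phi_s\rho_k}}{N\sqrt\eta\,\eta_k^2}.
\]
Let $\Phi=\sup_s\Phi_s$. We integrate, using $\Phi_0\prec t^{-4}$, \eqref{int}, \eqref{GGB} and $\int\sqrt{\rho_k}\,\eta_k^{-2}ds\le C\eta^{-5/4}$. This gives
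\[
\Phi\prec t^{-12}+\frac1{N^2\eta^{7/2}}+\frac{\sqrt\Phi}{N\eta^{7/4}}+\frac{\Phi}{N\eta^{3/2}}=t^{-12}+1+\sqrt\Phi+N^{-1/7}\Phi.
\]
Hence $\Phi=O_t(1)$. By rigidity and the spectral theorem, $|\Ex{u_i,Bu_j}|^2\le4N\eta^2\Phi_t=O_t(N^{-1/7})$, which is \eqref{que}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:upper}

\subsection{The sign symmetry}

Let $e_\alpha$ be uniform signs, independent of each other and of $(X,H)$. Put $\cE=\sum_\alpha e_\alpha\psi_\alpha\psi_\alpha^*$. This unitary matrix commutes with $X$ and is real if $\beta=1$. Hence $\cE H\cE=X+\cE\fB_t\cE$ has the same law as $H$. It has the same eigenvalues as $H$, its eigenvectors are $\cE u_i$, and its overlaps are
\[
\cA^e_{ij}=\sum_{\alpha,\mu}e_\alpha e_\mu M_{\alpha\mu},\qquad M_{\alpha\mu}=M^{ij}_{\alpha\mu}=N\,\overline{u_i(\alpha)}\,A_{\alpha\mu}\,u_j(\mu).
\]
In the conjugate case, $A_{\alpha\mu}$ stands for $\Ex{\psi_\alpha,A\bar\psi_\mu}$, and $u_j(\mu)$ is conjugated. We write $\Pb_e$ and $\E_e$ for probability and expectation given $(X,H)$. The Hanson--Wright inequality \cite{RV} gives, for $r\ge1$,
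\begin{equation}\label{HW}
\Pb_e\Big(|\cA_{ij}^e-\tr M|>C\big(\sqrt r\,\|M\|_2+r\|M\|\big)\Big)\le4e^{-r}.
\end{equation}

\subsection{Bounds on $\Lambda$ up to a factor $N^\epsilon$}

We first show that $\Lambda\prec1$. In the direct case this is known \cite{EHR}, but a short induction gives both cases.

Suppose that $\Lambda\prec N^\theta$ for every ensemble satisfying Assumption \ref{ass}. This is trivially true for $\theta=1$. Applied to $X/\sqrt{v_0}$, it gives $A_{\alpha\mu}\prec N^{\theta-1}$. We use \eqref{que} with the diagonal matrix $(NA_{\alpha\alpha})$ together with Lemma \ref{profile}, or \eqref{que2} in the conjugate case. This gives
\begin{equation}\label{trM}
\tr M=O_t(N^{\theta-1/14}+N^{-c_0}).
\end{equation}
Also $\|M\|_2=O_t(1)$ by \eqref{deloc}. So \eqref{HW} gives $\Lambda(H)=O_t(1+N^{\theta-1/14})$.

By Lemma \ref{det} we have $\Xi^+(H)\le N^{2\delta}\Lambda(H)$. By Lemmas \ref{comp} and \ref{det}(b), it follows that $\Lambda(W)=O_t(1+N^{\theta-1/14})$. Since $\tau$ is arbitrarily small, the hypothesis holds with $\max(\theta-1/14,0)$ in place of $\theta$. After fourteen steps it holds with $\theta=0$.

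From now on we therefore have, for every deterministic unit vector $q$,
\begin{equation}\label{apriori}
A_{\alpha\mu}\prec N^{-1},\qquad q(\alpha)\prec N^{-1/2},\qquad\tr M=O_t(N^{-c_0}).
\end{equation}

\subsection{Removing the factor $N^\epsilon$}

Apply \eqref{que} to the sum over $\alpha$ with $\mu$ fixed, and then to the sum over $\mu$. The weights are $X$-measurable and $\prec1$ by \eqref{apriori}. This gives
\begin{equation}\label{var}
N^2\sum_{\alpha,\mu}|A_{\alpha\mu}|^2\,\overline{u_i(\alpha)}u_k(\alpha)\,u_j(\mu)\overline{u_l(\mu)}=\delta_{ik}\delta_{jl}\,N^2\tr\Pi_iA\Pi_jA^*+O_t(N^{-1/14}).
\end{equation}
In the conjugate case $\Pi_j$ is transposed. By Lemma \ref{profile}, $\|M\|_2\le C$ with overwhelming probability.

Similarly, for deterministic unit vectors $q,q'$,
\begin{equation}\label{gram}
N\sum_\alpha\overline{q(\alpha)}q'(\alpha)\,\overline{u_i(\alpha)}u_j(\alpha)=\delta_{ij}\Ex{q,q'}+O_t(N^{-c_0}).
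\end{equation}
Split $A$ according to whether its singular values exceed $N^{-\kappa}$. By \eqref{deloc}, the small part contributes $O_t(N^{-\kappa})$ to $\|M\|$. The large part has rank at most $N^{2\kappa}$. Let $q_p$ run over its left singular vectors. By \eqref{gram}, the Gram matrix of the vectors $(\sqrt N\,\overline{u_i(\alpha)}q_p(\alpha))_\alpha$ is the identity up to $O_t(N^{2\kappa-c_0})$ in norm. The same holds on the right side. Hence $\|M\|\le2\|A\|+N^{-\kappa/2}$ with overwhelming probability.

Take $r=(D+4)\log N$ in \eqref{HW} and a union bound over $i,j$. With probability at least $1-N^{-D-1}$,
\begin{equation}\label{LH}
\Lambda(H)\le C_D\big(\sqrt{\log N}+\|A\|\log N\big).
\end{equation}
By \eqref{clusters} and Lemma \ref{det}(c), we have $\max_z\tr f_z(H)\le K+1$ with probability at least $1-2N^{-D-1}$, where $K=K(\delta,D+1)$. On this event $\Xi^+(H)\le(K+1)^2\Lambda(H)$. Lemma \ref{comp} transfers the bound to $\Xi^+(W)$, and Lemma \ref{det}(b) transfers it to $\Lambda(W)$. Rescaling $\mathring A$, or $A$ in the conjugate case, completes the proof. \qed

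\section{Proof of Theorem \ref{law}}\label{sec:law}

\subsection{Gaussian approximation}

The next lemma is a high-dimensional central limit theorem in the spirit of \cite{CCK,Koike}. Call $V$ \emph{admissible} if it is unitary, real if $\beta=1$, and block diagonal with blocks of size at most $K$.

\begin{lemma}\label{clt}
Fix $K$. There is an event $\Omega$ of overwhelming probability, determined by $(X,H)$, on which the following holds. For every admissible $V$, every set $\cI$ of pairs of indices, and every $1$-Lipschitz function $\varphi$,
\[
\Big|\E_e\varphi\Big(\max_\cI|(V^*\cA^eV)_{ij}|\Big)-\E\varphi\Big(\max_\cI|Z_{ij}|\Big)\Big|\le t^{1/5}.
\]
\end{lemma}

\begin{proof}
Write $B=A''$, so that $A=A'-\Ex{A'}+B$. We have $\sum_{p\le R}|\theta_p|\le N^\kappa$, $\|B\|\le2N^{-\kappa}$ and $\|B\|_2\le1$. The bounds \eqref{apriori} and \eqref{var} also apply to $B$. Therefore
\[
\cA^e_{ij}=\sum_{p\le R}\theta_p(\bar y_{ip}y_{jp}-\delta_{ij})+Q_{ij}+O_t(N^{-c_0}),
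\]
where the error does not depend on the signs, and
\[
y_{ip}=\sqrt N\sum_\alpha e_\alpha\overline{q_p(\alpha)}u_i(\alpha),\qquad Q_{ij}=N\sum_{\alpha\ne\mu}e_\alpha e_\mu\overline{u_i(\alpha)}B_{\alpha\mu}u_j(\mu).
\]
Let $F=(F_r)$ list the real and imaginary parts of all $N^{2\kappa}y_{ip}$ and $Q_{ij}$. Let $F'$ be the Gaussian vector formed in the same way from $N^{2\kappa}g_{ip}$ and $\sigma_B(\gamma_i,\gamma_j)\xi_{ij}$, and let $\mathsf C$ be its covariance. Each $F_r$ is a homogeneous multilinear polynomial in the signs, of degree $d_r\in\{1,2\}$. Let $D_{\alpha,r}$ be the sum of its monomials that contain $e_\alpha$, and put $\Gamma_{rr'}=d_r^{-1}\sum_\alpha D_{\alpha,r}D_{\alpha,r'}$. Then $\E_e\Gamma_{rr'}=\E_eF_rF_{r'}$.

\emph{Step 1.} We claim that, with overwhelming probability,
\begin{equation}\label{stein}
\E_e\max_{r,r'}|\Gamma_{rr'}-\mathsf C_{rr'}|\le C\sqrt t,\qquad\sum_\alpha\E_e\max_r|D_{\alpha,r}|^3\le N^{-1/4}.
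\end{equation}
By Hoeffding's inequality and \eqref{HW}, the maxima cost only logarithmic factors. The parts of $y_{ip}$ and $Q_{kl}$ that contain $e_\alpha$ are
\[
\sqrt Ne_\alpha\overline{q_p(\alpha)}u_i(\alpha)\quad\text{and}\quad Ne_\alpha\big[\overline{u_k(\alpha)}h_l(\alpha)+\overline{h_k(\alpha)}u_l(\alpha)\big],\qquad h_l(\alpha)=\sum_{\mu\ne\alpha}B_{\alpha\mu}e_\mu u_l(\mu).
\]
Since $h_l(\alpha)\prec N^{-1}$, both are $O_t(N^{-1/2})$. This gives the second bound in \eqref{stein}. For the first, we consider three kinds of entries.

For two linear coordinates, $\Gamma_{rr'}$ does not depend on the signs. By \eqref{gram} and \eqref{que2}, it equals $\mathsf C_{rr'}+O_t(N^{4\kappa-c_0})$.

For two quadratic coordinates, $\Gamma_{rr'}$ is a sum of boundedly many quadratic forms in the signs. Their matrices have the form $N^2J_1B_1J_2J_3B_2J_4$. Here the $J_k$ are diagonal with entries $O_t(N^{-1/2})$, and each $B_k$ is the off-diagonal part of $B$ or its conjugate. Their Hilbert--Schmidt norms are $O_t(\|B\|\|B\|_2)=O_t(N^{-\kappa})$, and this bounds the fluctuation. For the mean, $\E_eQ_{ij}\bar Q_{kl}$ equals
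\[
N^2\sum_{\alpha\ne\mu}\Big[|B_{\alpha\mu}|^2\,(\bar u_iu_k)(\alpha)\,(u_j\bar u_l)(\mu)+B_{\alpha\mu}^2\,(\bar u_i\bar u_l)(\alpha)\,(u_ju_k)(\mu)\Big].
\]
The missing terms $\alpha=\mu$ total $O_t(N^{-1})$. By \eqref{var}, \eqref{que2} and Lemma \ref{profile}, the mean is
\[
\big(\delta_{ik}\delta_{jl}+(2-\beta)\delta_{il}\delta_{jk}\big)\sigma_B^2(\gamma_i,\gamma_j)+O(\sqrt t).
\]
Since $\bar Q_{kl}=Q_{lk}$, this determines all the real covariances, and they agree with $\mathsf C$.

For a mixed pair, $\mathsf C_{rr'}=0$. One kind of term in $\Gamma_{rr'}$ is $N^{2\kappa+3/2}\sum_\mu e_\mu u_l(\mu)c_\mu$, where by \eqref{que}
\[
c_\mu=\sum_{\alpha\ne\mu}\overline{q_p(\alpha)}B_{\alpha\mu}u_i(\alpha)\overline{u_k(\alpha)}=\delta_{ik}\Ex{q_p,\Pi_iB\psi_\mu}+O_t(N^{-3/2-1/14}).
\]
This term is $N^{2\kappa}O_t(\|BN\Pi_iq_p\|+N^{-1/14})$. Expand $BN\Pi_iq_p$ in the eigenvectors of $A$, which are also eigenvectors of $B$. Since $Bq_p=\Ex{A'}q_p$ with $|\Ex{A'}|\le N^{\kappa-1}$, and $\|B\|_2\le1$, Lemma \ref{profile} gives $\|BN\Pi_iq_p\|=O_t(N^{-c_0})$. The other kind of term contains $u_i(\alpha)u_l(\alpha)$. It is of the same form if $\beta=1$, and it is smaller by \eqref{que2} if $\beta=2$. As $\tau\ll\kappa\ll c_0$, the claim \eqref{stein} follows.

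Conjugating by $V$ replaces $F$ by a linear image whose $\ell^\infty\to\ell^\infty$ norm is at most $C_K$. It changes $\mathsf C$ by $O(N^{-2/3})$, because $g$ and $\xi$ are invariant and $\sigma_B^2$ is Lipschitz. So \eqref{stein} holds for all admissible $V$ on the same event, with other constants. We may therefore take $V=1$.

\emph{Step 2.} Flipping $e_\alpha$ sends $D_\alpha$ to $-D_\alpha$ and $F$ to $F-2D_\alpha$. Also $\sum_\alpha D_{\alpha,r}=d_rF_r$. Hence, for any function $\Psi$,
\[
\E_eF_r\Psi(F)=\frac1{2d_r}\sum_\alpha\E_eD_{\alpha,r}\big[\Psi(F)-\Psi(F-2D_\alpha)\big].
\]
For smooth $\phi$, let $|\phi|_n$ be the supremum of the sum of the absolute values of its partial derivatives of order $n$. Differentiate $\E_e\phi(\sqrt sF+\sqrt{1-s}F')$ in $s$, with $F'$ independent and averaged over. Use Gaussian integration by parts for $F'$, and the last identity with Taylor's formula for $F$. By \eqref{stein},
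\begin{equation}\label{slep}
|\E_e\phi(F)-\E\phi(F')|\le C\big(|\phi|_2\sqrt t+|\phi|_3N^{-1/4}\big).
\end{equation}

Regard \eqref{Z} as a function of the coordinates, with the real and imaginary parts of each $g_{ip}$ smoothly truncated at $N^\kappa$. The truncation has a negligible effect, since $y_{ip}$ and $g_{ip}$ are sub-Gaussian with bounded variance. Because of the scaling by $N^{2\kappa}$, the functions $\Re(e^{\ii\vartheta}Z_{ij})$ have $|\cdot|_n\le C$ for $n=1,2,3$. Put $h=t^{1/4}$, and let $\phi$ be $\varphi$, mollified at scale $h$, evaluated at
\[
h\log\sum_{(i,j)\in\cI}\ \sum_{n=1}^N\exp\big(h^{-1}\Re(e^{2\pi\ii n/N}Z_{ij})\big).
\]
Then $|\phi|_n\le Ch^{1-n}$. Replacing the functional in the lemma by $\phi$ changes each expectation by $O(h\log N)$. Now \eqref{slep} gives the result.
\end{proof}

\subsection{Bounds on the contribution of clusters}

\begin{proof}[Proof of Theorem \ref{law}]
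Take $K=K(\delta,1)$ in \eqref{clusters}. Let $\Omega'$ be the part of $\Omega$ on which $H$ is rigid and all clusters have at most $K$ elements. Let $\cI_0$ be the set of pairs of isolated indices, and put
\[
\Lambda_0=\max_{\cI_0}|\cA^e_{ij}|,\qquad\Lambda_1=\max_{I,J\text{ clusters}}\big\|(\cA^e_{ij})_{i\in I,j\in J}\big\|.
\]
By \eqref{LH}, with probability at least $1-3N^{-1}$ the event $\Omega'$ holds and $\Lambda_1\le\log^2N$. In that case Lemma \ref{det} gives
\begin{equation}\label{squeeze}
\Lambda_0-N^{-\delta/3}\le\Xi^\pm(\cE H\cE)\le\Lambda_1+N^{-\delta/3}.
\end{equation}
For the lower bound on $\Xi^-$, note that the point of $\cZ_i$ nearest to an isolated $\lambda_i$ has $I(z)=\{i\}$, and so $\tr f_z\le1+N^{-\delta/2}$.

Take $Z$ independent of $H$. By \eqref{clusters}, the pair at which $|Z_{ij}|$ is maximal lies outside $\cI_0$ with conditional probability at most $2N^{-3\delta/4}$, given $Z$. Since $\E\max|Z_{ij}|\le C\log N$,
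\begin{equation}\label{argmax}
\E\Big(\max_{i,j}|Z_{ij}|-\max_{\cI_0}|Z_{ij}|\Big)\le CN^{-3\delta/4}\log N.
\end{equation}
Apply Lemma \ref{clt} with $\cI=\cI_0$ and piecewise linear $\varphi$. It shows that $\Lambda_0$ satisfies the conclusion of the theorem.

We next show that $\Lambda_1$ is close to $\Lambda_0$. Let $V$ have independent Haar distributed blocks on the clusters, and let $\Lambda^V=\max_{i,j}|(V^*\cA^eV)_{ij}|$. Then $\Lambda^V\ge\Lambda_0$. By Lemma \ref{clt} with $\varphi(x)=x$, and by \eqref{argmax},
\[
\E\,\mathbf 1_{\Omega'}(\Lambda^V-\Lambda_0)\le N^{-\delta/2}.
\]
There are clusters $I,J$ and unit vectors $x,y$ supported on them with $|\Ex{x,\cA^ey}|=\Lambda_1$. If $I=J$ we may take $x=y$, because the block is Hermitian. Put $h=N^{-\delta/(20K)}$. With conditional probability at least $c(h/\log^2N)^{4K}$, the first columns of the corresponding blocks of $V$ are within $h/(2\log^2N)$ of $x$ and $y$. If also $\Lambda_1\le\log^2N$, then $\Lambda^V\ge\Lambda_1-h$. By Markov's inequality,
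\[
\Pb(\Lambda_1\ge\Lambda_0+2h)\le C\Big(\frac{\log^2N}{h}\Big)^{4K}\frac{N^{-\delta/2}}{h}+\frac3N\le N^{-\delta/5}.
\]

With \eqref{squeeze}, this shows that both $\Xi^+(H)$ and $\Xi^-(H)$ satisfy the conclusion of the theorem. By Lemma \ref{comp}, so do $\Xi^\pm(W)$. The multiplicative error there is harmless, since only $x\le\log^2N$ matters. Finally, $\Xi^-(W)\le\Lambda(W)\le(1+N^{-1})\Xi^+(W)$ with overwhelming probability.
\end{proof}

\subsection{Proof of Corollary \ref{cor}}

By Theorem \ref{law}, it is enough to study $\max|Z_{ij}|$. The diagonals of $A$ and $A''$ differ by a vector $\mathbf d$ of $\ell^1$ norm at most $2N^\kappa$, so $\|S\mathbf d\|\le CN^{\kappa-1/2}$. Hence, uniformly on $[-2,2]^2$,
\begin{equation}\label{total}
\sum_{p\le R}\theta_p^2+\sigma_{A''}^2=\sigma_A^2+o(1).
\end{equation}

(i) The upper bound is Theorem \ref{main}. The variables $Z_{2k-1,2k}$ are independent. Given $(g_{2k,p})_p$, each is a centered Gaussian of variance $\sum_p\theta_p^2|g_{2k,p}|^2+\sigma_{A''}^2$. By \eqref{total} and the Paley--Zygmund inequality, this variance exceeds $c$ with probability at least $c$. If $R\ge1$, it also exceeds $\frac14\|A\|^2\log N$ with probability at least $N^{-1/3}$. A standard Gaussian exceeds $\frac12\sqrt{\log N}$ in modulus with probability at least $N^{-1/3}$. So, with probability tending to one, some $|Z_{2k-1,2k}|$ exceeds $c\sqrt{\log N}$, and if $R\ge1$ some exceeds $\frac14\|A\|\log N$. If $R=0$, then $\|A\|\log N\le1$.

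(ii) The variable $\Re(e^{\ii\vartheta}Z_{ij})$ is a centered Gaussian quadratic form of operator norm at most $\|A\|$, plus an independent Gaussian. Its variance is at most $v=(1+\delta_{ij})\sigma_*^2/\beta+o(1)$. By Bernstein's inequality, it exceeds $\sqrt{2vr}+2\|A\|r$ with probability at most $e^{-r}$. Take $r=(2+\epsilon)\log N$ off the diagonal and $r=(1+\epsilon)\log N$ on it. A union bound over $i,j$ and finitely many $\vartheta$ gives the upper bound.

For the lower bound, choose disjoint sets $I,J$ of at least $c_\epsilon N$ indices such that $\sigma_A^2(\gamma_i,\gamma_j)\ge\sigma_*^2-\epsilon$ on $I\times J$. By Bernstein's inequality, with probability tending to one,
\[
\max_{j,j'}\Big|\sum_p\theta_p^2(\bar g_{jp}g_{j'p}-\delta_{jj'})\Big|\le C\big(\|A\|\sqrt{\log N}+\|A\|^2\log N\big)=o(1).
\]
Given $(g_{jp})_{j\in J}$, the variables $(\Re Z_{ij})_{I\times J}$ are then jointly Gaussian, with correlations $o(1)$ and variances at least $(\sigma_*^2-2\epsilon)/\beta$. Slepian's lemma gives the lower bound.

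(iii) Take $\kappa<\epsilon$. Then $R=0$, and the $(Z_{ij})_{i\le j}$ are independent Gaussians. We have $x_N^2\sim4\sigma_*^2\beta^{-1}\log N$. Put $x=x_N+y\sigma_*^2/(\beta x_N)$. For every $\epsilon'>0$, the pairs with $\sigma_A\le\sigma_*-\epsilon'$ contribute $o(1)$ to $\sum_{i<j}\Pb(|Z_{ij}|>x)$. By the Gaussian tail asymptotics, this sum tends to $e^{-y}$. So the off-diagonal maximum has the stated limit.

It remains to exclude the diagonal. Let $\psi=\sigma_A^{-2}$ and $k_{ij}=\exp(-\beta x^2\psi(\gamma_i,\gamma_j)/2)$. Then $\sum_{i,j}k_{ij}\le Cx$ and $\Pb(|Z_{ii}|>x)\le Ck_{ii}^{1/2}/x$. Since $\psi$ is symmetric,
\[
(k_{ii}k_{jj})^{1/2}\le k_{ij}\exp\big(Cx^2|\gamma_i-\gamma_j|^2\|\partial_1\partial_2\psi\|_\infty\big).
\]
By Cauchy--Schwarz, the $\gamma_i$ in a union of $n$ disjoint intervals of length $L/x$ contribute at most
\[
C\sqrt{n/x}\,\exp\big(CL^2\|\partial_1\partial_2\psi\|_\infty\big)
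\]
to $\sum_i\Pb(|Z_{ii}|>x)$. Along a subsequence, $\sigma_A^2$ converges in $C^2$ to a function $\sum_kc_kU_k(\cdot/2)U_k(\cdot/2)$ with exponentially decaying coefficients.

If $c_k=0$ for all $k\ge1$, then $\|\partial_1\partial_2\psi\|_\infty\to0$. We cover $[-2,2]$ with $n\le Cx/L$ intervals and let $L\to\infty$. Otherwise, the restriction of the limit to the diagonal equals $\sum_kc_k\sin^2((k+1)\vartheta)/\sin^2\vartheta$ at $2\cos\vartheta$, which is analytic and not constant. It takes the value $\lim\sigma_*^2$ at finitely many points at most. Indices outside a fixed neighbourhood of these points contribute $O(N^{-c})$. For the others we take $L=1$, and $n/x$ is as small as we like. In both cases the diagonal contributes $o(1)$. \qed

\section{Proof of Lemmas \ref{comp} and \ref{crowd}}\label{sec:last}

\subsection{The comparison}

Fix the sign $\pm$. Put $Y=N\phi_zA\phi_{z'}$, $\tilde Y=N\phi_{z'}A^*\phi_z$, $k=\lceil N^\delta\rceil$ and
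\[
F=\Big(\sum_{z,z'\in\cZ}\tr(Y\tilde Y)^k\Big)^{1/2k}.
\]
Since $|\cZ|\le N^3$, we have $\Xi\le F\le(1+N^{-\delta/2})\Xi$. The formula $f_z=\frac{\Im z}{2\ii}(G(z)-G(\bar z))$ extends $F^{2k}$ analytically to non-Hermitian matrices. The conjugate case differs only by transposes, which we omit.

\emph{Derivative bounds.} Consider a rigid matrix with $\|u_n\|_\infty\le N^{-1/2+\delta/20}$ for all $n$, in the standard basis. Add to it any complex matrix $\Theta$ supported on $\{a,b\}^2$, with $\|\Theta\|\le N^{-C_1\delta}$ for a large absolute constant $C_1$. By Lemma \ref{det}(a), the entries of $G(z)$ are at most $N^{3\delta}$. So $G$ changes by $-G\tilde\Theta G$, where $\tilde\Theta$ is supported on $\{a,b\}^2$ and $\|\tilde\Theta\|\le2\|\Theta\|$. In the unperturbed eigenbasis, the $(n,l)$ entry of $f_z$ changes by at most
\[
\frac{C\|\Theta\|\,N^{\delta/10}\,\Im z}{N\,|\lambda_n-z|\,|\lambda_l-z|}.
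\]

For a matrix $P$ in this basis, let $\|P\|_\star$ be the sum of the Euclidean norms of all its rows and columns. By Lemma \ref{det}(a), $f_z$ changes by at most $N^{3\delta}\|\Theta\|$ in this norm. Since $|\tr P|\le\|P\|_\star$ and $\tr f_z\ge N^{-3\delta}$, the matrix $\phi_z$ changes by at most $N^{C\delta}\|\Theta\|$. Also $\|\phi_z\|_\star\le2N^\delta$.

We have $\|P\cA P'\|_1\le\|P\|_\star\|P'\|_\star\Lambda$, and $\Lambda\le2N^{2\delta}F$ by Lemma \ref{det}. Therefore $Y$ and $\tilde Y$ change by at most $\theta F$ in trace norm, where $\theta=N^{C\delta}\|\Theta\|$. It follows that $F^{2k}$ changes by at most
\[
2k\theta F\sum_{z,z'}(\|Y\|+\theta F)^{2k-1}\le4k\theta(1+2\theta)^{2k}F^{2k}\le\tfrac12F^{2k}.
\]
Here we used the H\"older and Minkowski inequalities in $\ell^{2k}(\cZ^2)$, together with $|\cZ|^{1/k}\le2$. So $\mathcal L=\log F$ is analytic in $\Theta$ and changes by at most $1$ on this ball. By Cauchy's estimates, its derivatives of orders $1$ to $5$ are at most $N^{C\delta}$ on the ball of half the radius.

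\emph{Replacement.} Replace the entries of $H$ by those of $W$, one at a time. All intermediate ensembles satisfy Assumption \ref{ass}. Let $p(y)$ be the largest value of $\Pb(\mathcal L\ge y)$ among them. Put $h=N^{-\delta}$, and let $\chi$ increase smoothly from $0$ at $y$ to $1$ at $y+h$.

In one replacement, let $Q$ be the matrix with the entry in question set to zero. Consider the event that the derivative bounds hold for all values of this entry of modulus at most $N^{-1/4}$. It depends only on $Q$. It has overwhelming probability, by Theorem \ref{local}(i) and the preceding step. On this event, $\chi(\mathcal L)$ vanishes for all these values unless $\mathcal L\ge y-h$ for all of them.

We expand $\chi(\mathcal L)$ around $Q$ to fourth order and use the moment matching. Larger values of the entry are negligible by the moment bounds. So, for any $D$, the replacement changes $\E\chi(\mathcal L)$ by at most
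\[
N^{C\delta}(tN^{-2}+N^{-5/2})\,p(y-h)+N^{-D-3}.
\]
Summing over the replacements and using $\delta\ll\tau$, we get
\[
p(y+h)\le\Pb(\mathcal L(H)\ge y)+N^{-\tau/2}p(y-h)+N^{-D-1}.
\]
Iterating $n=\lceil2(D+1)/\tau\rceil$ times gives
\[
p(y+2nh)\le(1+N^{-\tau/3})\,\Pb(\mathcal L(H)\ge y)+N^{-D}.
\]
Since $\Xi\le F\le(1+N^{-\delta/2})\Xi$, this proves Lemma \ref{comp}. The argument is symmetric in $W$ and $H$. \qed

\subsection{The overcrowding estimate}

Given $X$, the eigenvalues of $H$, listed in random order as $\nu_1,\dots,\nu_N$, have density proportional to
\[
\prod_{k<l}|\nu_k-\nu_l|^\beta\,e^{-\beta N|\nu|^2/4t}\,\Psi(\nu),\qquad\Psi(\nu)=\int\exp\Big(\frac{\beta N}{2t}\tr XV\operatorname{diag}(\nu)V^*\Big)dV,
\]
where $dV$ is Haar measure. The function $\Psi$ is convex and symmetric.

For $k\le K$ write $\nu_k=\mu+r\omega_k$, with $r>0$, $\sum_k\omega_k=0$ and $|\omega|=1$. Condition on $X$, $\mu$, $\omega$ and $(\nu_l)_{l>K}$. As a function of $r$, $\Psi$ is convex. By averaging over permutations, it is at least its value at $r=0$. So it is nondecreasing. The conditional density of $r$ is proportional to
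\[
r^{a-1}e^{-\beta Nr^2/4t}\,\Psi\prod_{k\le K<l}|\mu+r\omega_k-\nu_l|^\beta,\qquad a=(K-1)(1+\beta K/2).
\]

Let $\Delta=\Delta_i$, and let $n=N^{\epsilon'}$ with $\epsilon'$ small. Let $\mathcal C$ be the following event:
\begin{itemize}
\item $|\mu-\gamma_i|\le n\Delta$;
\item at most $n^2$ of the $\nu_l$ with $l>K$ lie within $\Delta$ of $\mu$;
\item the others satisfy $\Delta^2\sum_l(\nu_l-\mu)^{-2}\le n^2$.
\end{itemize}
Assume $\mathcal C$, and let $r\le r_1=\Delta/n$. The Gaussian factor is comparable to $1$, since $N\Delta^2\le t$. The product over the distant $\nu_l$ is comparable to its value at $r=0$, since the linear terms in its logarithm cancel. So on $[0,r_1]$ the density is comparable to a multiple of $r^{a-1}|P(r)|^\beta\Psi$, where $P$ is a polynomial of degree at most $d=Kn^2$.

By Markov's inequality for polynomials, $|P|$ is at least half of its maximum on $[0,r_1]$ throughout some subinterval of length $\ell=r_1/(4d^2)$. At least half of this subinterval lies in $[\ell/2,r_1]$. Let $r_0=\sqrt KN^{-\delta'}\Delta$, which is at most $\ell/2$ for small $\epsilon'$. Since $\Psi$ is nondecreasing, we obtain
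\[
\Pb(\mathcal C,\ r\le r_0)\le C(r_0/\ell)^a\,\Pb(\mathcal C,\ r\le r_1).
\]

Multiply both sides by $N!/(N-K)!$, so that they count ordered $K$-tuples of eigenvalues. By rigidity and \eqref{spacing}, two things hold with overwhelming probability. The tuple $(\lambda_i,\dots,\lambda_{i+K-1})$ satisfies $\mathcal C$, and at most $n^2$ eigenvalues lie within $2n\Delta$ of $\gamma_i$. So the probability in Lemma \ref{crowd} is at most $Cn^{2K}(n^5N^{-\delta'})^a+N^{-D}$ for every $D$. Choosing $\epsilon'$ small completes the proof. \qed

\end{document}
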